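\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[equation]{Example}
\newtheorem{defn}[equation]{Definition}

\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\A{\mathbb A}
\def\cO{\mathcal O}\def\cD{\mathcal D}\def\cH{\mathscr H}\def\cL{\mathcal L}
\def\cE{\mathcal E}\def\cA{\mathcal A}\def\cC{\mathcal C}
\def\fg{\mathfrak g}\def\fk{\mathfrak k}\def\fm{\mathfrak m}\def\fn{\mathfrak n}
\def\fu{\mathfrak u}\def\fl{\mathfrak l}\def\fq{\mathfrak q}
\def\Qp{\overline{\Q}_p}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\val}{val}
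\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\spe}{sp}

\title[$p$-adic interpolation and non-vanishing of twists]
{$p$-adic interpolation and non-vanishing of twists for Langlands--Shahidi $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal representation of a maximal Levi subgroup of a split semisimple group over a totally imaginary field $F$, cohomological and essentially tempered at infinity. Under criticality and Panchishkin hypotheses, we prove that the product of ratios of consecutive critical values of the Langlands--Shahidi $L$-functions of the Hecke twists of $\pi$ is interpolated by a quotient of two $p$-adic measures. When the critical range is long enough, we separate the individual $L$-functions and deduce that the central value is nonzero for almost all twists in a cyclotomic tower. If $F$ contains a CM field, a preliminary twist meets all the hypotheses. Thus every Langlands--Shahidi $L$-function of every such $\pi$ has infinitely many twists with nonzero central value. No genericity, self-duality or integral representation is needed.
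\end{abstract}

\maketitle
{\Small\tableofcontents}

\section{\bf Introduction}

The constant terms of Eisenstein series give access to many automorphic $L$-functions for which no integral representation is known. Harder's theory of Eisenstein cohomology turns these constant terms into arithmetic information on ratios of consecutive critical values; see \cite{Har87,HR,Rag,Hos1,Hos2,NR}. Raghuram and Zou \cite{RZ} recently supplied the archimedean part of this theory for an arbitrary complex group, up to an undetermined rational factor. They also name a goal that lies behind Harder's interest in that factor, namely $p$-adic functions interpolating the global ratios. In this article we construct such functions, for every maximal parabolic subgroup of every split group over a totally imaginary field, and we use them to prove the non-vanishing of central values.

\medskip

Let $F$ be totally imaginary, let $G/F$ be split, semisimple and simply connected, and let $P=MN$ be a maximal parabolic subgroup with fundamental weight $\gamma\colon M\to\mathbb G_m$. Write $r_1,\dots,r_m$ for the Langlands--Shahidi representations of $\widehat M$. Let $\pi$ be a cuspidal representation of $M(\A)$ of cohomological type (Definition~\ref{def:coh}), and put $\pi_\chi=\pi\otimes(\chi\circ\gamma)$ for a Hecke character $\chi$. We assume that $0$ and $1$ are critical for each $L(s,\pi,r_j)$, that $\pi$ lies on or to the right of the unitary axis, and that $\pi$ satisfies a Panchishkin condition at a prime $p$. Let $\Gamma\simeq\Z_p^d$ be the Galois group of any $\Z_p^d$-extension of $F$. Our main result, Theorem~\ref{thm:main}, gives measures $\mu$ and $\nu\neq0$ on $\Gamma$ such that
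\begin{equation}\label{eq:intro}
 \mu(\chi)\ =\ \nu(\chi)\prod_{j=1}^m \cE_p(0,\pi_\chi,r_j)\,
 \frac{L_\infty(0,\pi_\chi,r_j)\,L^S(0,\pi_\chi,r_j)}{L_\infty(1,\pi_\chi,r_j)\,L^S(1,\pi_\chi,r_j)}.
\end{equation}
Here $\cE_p$ is an explicit Euler factor. The character $\chi$ runs through all algebraic Hecke characters of $\Gamma$ in a natural range of infinity types, with arbitrary conductor at $p$.

\medskip

Since the infinity type is allowed to move, \eqref{eq:intro} links the centre of the critical strip to the region of absolute convergence. When the critical range reaches that region, we interpolate each ratio separately (Theorem~\ref{thm:single}) and show that almost all cyclotomic twists of the central value are nonzero (Theorem~\ref{thm:nonvanishing}). Over a CM field the hypotheses become automatic after twisting by a character of large infinity type. This gives Corollary~\ref{cor:CM}: {\it if $F$ contains a CM field and $\pi$ is any cuspidal representation of cohomological type, with unitary normalization $\pi^u$, then for each $j$ there are infinitely many unitary Hecke characters $\chi$ with}
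$$
 L^S(\tfrac12,\pi^u,r_j\otimes\chi)\neq0 .
$$
This covers the Rankin--Selberg, exterior square and symmetric square $L$-functions of regular algebraic cuspidal representations of general linear groups of any rank. It also covers the exterior cube for $\GL_6$, $\GL_7$ and $\GL_8$, the triple product for $\GL_2\times\GL_3\times\GL_5$, the spin $L$-function of $\mathrm{GSp}_6$, and the $L$-functions of degrees $27$ and $56$ for $E_6$ and $E_7$; see the lists in \cite{Lan,Sha}.

\medskip

The idea of studying $L$-values through the $p$-ordinary part of Eisenstein cohomology is Harder's \cite{Har11}. A different $p$-adic form of the Langlands--Shahidi method was proposed for $\SL_2$ in \cite{GMPS}. Where a suitable integral representation exists, one can do better than \eqref{eq:intro} and construct the $p$-adic $L$-function itself. This has been done for Hecke characters \cite{Kat}, for $\GL_{n+1}\times\GL_n$ \cite{Jan}, for $\GL_{2n}$ with Shalika models \cite{DJR}, for unitary groups \cite{EHLS}, and recently for $\GL_n\times\GL_n$ \cite{EK}. Analytic methods give non-vanishing of character twists at the centre for $\GL_n$ with $n\le4$ \cite{Roh,Luo,RY}. The passage from $p$-adic interpolation to non-vanishing that we use is the one in \cite{Jan,DJR,Eis}. We know of no earlier interpolation or central non-vanishing theorem for general Langlands--Shahidi $L$-functions.

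\medskip

The proof works with cycles. A cuspidal class on $M$ gives two compactly supported classes on the locally symmetric space of $G$, one from $P$ and one from the opposite parabolic $\bar P$. Stokes's theorem for a truncated Eisenstein series shows that they are proportional, and the factor is the constant term (Proposition~\ref{prop:relation}). No Manin--Drinfeld principle is required. The archimedean factor is needed exactly, and in our normalization the undetermined number of \cite{RZ} is a sign (Proposition~\ref{prop:arch}). The main step is to lift both cycles to Hida's ordinary cohomology over the Iwasawa algebra and to compute all their specializations (Proposition~\ref{prop:special}). The degree shift in this step is related to those in \cite{Hau} and \cite[\S5]{ACC}. Ordinary cohomology is finitely generated, so the ratio of the two lifts is a quotient of measures.

\medskip

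We end by saying what is not proved. The quotient $\mu/\nu$ should be a product of ratios of $p$-adic $L$-functions, but we do not construct those, and we do not locate the zeros of $\nu$. The characters in Corollary~\ref{cor:CM} have large infinity type. For twists of finite order we need the hypotheses of Theorem~\ref{thm:nonvanishing}.

\section{\bf Preliminaries}

\subsection{Basic notations}
Let $F$ be a totally imaginary number field with ad\`ele ring $\A$, and put $\Sigma=\Hom(F,\C)$. Fix a prime $p$ and a field isomorphism $\C\simeq\Qp$, which will be used without mention. Normalize $\val$ by $\val(p)=1$. Each $\tau\in\Sigma$ then determines a place $v\mid p$ and extends to $F_v$; we write $\tau\mid v$. At a finite place, $\varpi_v$ is a uniformizer and $q_v$ is the order of the residue field.

Let $G$ be a simply connected semisimple Chevalley group over $F$, with maximal torus $T$, root system $\Phi$ and Chevalley basis $\{X_\alpha\}$. The set of roots in a subgroup $U$ is $\Phi(U)$, and a bar denotes the opposite subgroup. Fix a maximal parabolic subgroup $P=MN$ with $T\subset M$, and a Borel subgroup $B_M\supset T$ of $M$. Let $w_M$ be the longest Weyl element of $M$. The letter $Q=MN_Q$ always stands for one of $P$ and $\bar P$; it has half-sum $\rho_Q$ and modulus $\delta_Q$. The fundamental weight $\gamma$ attached to $P$ is a character of $M$. Put
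$$
 \Phi_j=\{\alpha\in\Phi(N):\langle\gamma,\alpha^\vee\rangle=j\}.
$$
This set is nonempty exactly for $1\le j\le m$, and $r_j$ is the representation of $\widehat M$ with weights $\alpha^\vee$, $\alpha\in\Phi_j$.

Parabolic induction and Jacquet modules are normalized, and $I_Q=\Ind_Q^G$. For parabolic subgroups $R_i=LU_i$ with a common Levi subgroup, the standard intertwining operator is the continuation of
$$
 (J_{R_2|R_1}\varphi)(g)=\int_{U_2\cap\bar U_1}\varphi(ug)\,du .
$$
We write $J(s)$, with a subscript for a set of places, for $J_{\bar P|P}$ on $I_P(\pi\otimes|\gamma|^s)$. Sections are extended in $s$ by keeping their restriction to the standard maximal compact subgroup fixed.

We shall use the following fact \cite{LS}. It also shows that nothing is lost by taking $G$ simply connected.

\begin{lemma}\label{lem:restrict}
Let $f\colon M_1\to M_2$ be a homomorphism of split reductive groups with central kernel, whose image contains the derived group. If $\pi_2$ is a cuspidal representation of $M_2(\A)$, then each $\pi_{2,v}\circ f$ is a finite direct sum of irreducible representations, and there is a cuspidal representation $\pi_1$ of $M_1(\A)$ such that each $\pi_{1,v}$ is one of the summands.
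\end{lemma}

\subsection{Hecke characters and measures}
A Hecke character $\chi$ is algebraic of type $k=(k_\tau)\in\Z^\Sigma$ if $\chi_\infty(x)=\prod_\tau\tau(x)^{k_\tau}$. Its avatar $\hat\chi(x)=\chi(x_f)\prod_\tau\tau(x_p)^{k_\tau}$ is a continuous character of $F^\times\backslash\A^\times$ with values in the $p$-adic units.

Let $\Gamma\simeq\Z_p^d$, $d\ge1$, be a quotient of $F^\times\backslash\A^\times$. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, which we enlarge finitely many times. Put $\Lambda=\cO[[\Gamma]]$, and let $\kappa\colon F^\times\backslash\A^\times\to\Lambda^\times$ be the tautological character. It is trivial at infinity and unramified outside $p$. We call $\chi$ a \emph{character of $\Gamma$} if $\hat\chi$ factors through $\Gamma$. In that case $\mu(\chi)$ denotes the value of $\mu\in\Lambda$ at $\hat\chi$. A nonzero $\mu$ cannot vanish at all characters of finite order. If $d=1$ it has only finitely many zeros.

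\section{\bf \texorpdfstring{$L$}{L}-functions, criticality and the Panchishkin condition}

\subsection{Cohomological representations}
Write a cuspidal representation of $M(\A)$ as $\pi=\pi^u\otimes|\gamma|^{s(\pi)}$, with $\pi^u$ unitary and $s(\pi)\in\R$.

\begin{defn}\label{def:coh}
We say that $\pi$ is of \emph{cohomological type} if there are strictly $B_M$-dominant weights $\xi_\tau\in X^*(T)$, $\tau\in\Sigma$, with
\begin{equation}\label{eq:purity}
 \xi_\tau+w_M\xi_{\bar\tau}=2s(\pi)\gamma,
\end{equation}
such that the component of $\pi$ at the complex place defined by $\tau$ is induced from the character $t\mapsto\xi_\tau(t)\overline{(w_M\xi_{\bar\tau})(t)}$ of $B_M(\C)$.
\end{defn}

A cuspidal representation whose archimedean components are cohomological and essentially tempered has this form after twisting by $\delta_P^{-1/2}$ \cite[Proposition~4.5]{RZ}. This twist moves the point of evaluation of \cite{RZ} to $s=0$. Note that $2s(\pi)\in\Z$. If $\chi$ has type $k$, then $\pi_\chi$ is of cohomological type with weights $\xi_\tau+k_\tau\gamma$.

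Put $\xi_\tau^u=\xi_\tau-s(\pi)\gamma$. Following \cite{RZ}, we call $\pi$ \emph{hyper-critical} if
\begin{equation}\label{eq:hyper}
 |\langle\xi^u_\tau,\alpha^\vee\rangle|>j\,|s(\pi)|\qquad(\tau\in\Sigma,\ \alpha\in\Phi_j,\ 1\le j\le m).
\end{equation}
This says that $0$ and $1$ are critical for every $L(s,\pi,r_j)$. Equivalently, $\xi_\tau$ and $-w_M\xi_{\bar\tau}$ lie in a common open Weyl chamber of $G$, which is then the chamber of $\xi^u_\tau$.

\begin{defn}
Let $\pi$ be hyper-critical. An algebraic Hecke character $\chi$ of type $k$ is \emph{admissible} if $s(\pi_\chi)\ge0$ and $\xi_\tau+k_\tau\gamma$ lies in the open chamber of $\xi_\tau$ for every $\tau$.
\end{defn}

\subsection{The condition at \texorpdfstring{$p$}{p}}

\begin{defn}[\bf Panchishkin condition]\label{def:panch}
We require, for each $v\mid p$, a parabolic subgroup $R_v=L_vU_v\supset B_M$ of $G$, with $T\subset L_v\subset M$, such that:
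\begin{enumerate}
\item $\langle\xi_\tau,\alpha^\vee\rangle>0$ for all $\tau\mid v$ and $\alpha\in\Phi(U_v)$;
\item $\pi_v\subset\Ind_{M\cap R_v}^M\sigma_v$, where $\sigma_v$ is an irreducible subquotient of the principal series of $L_v(F_v)$ attached to a character $\theta_v$ of $T(F_v)$;
\item the central character $\omega_{\sigma_v}$ makes $\omega_{\sigma_v}(z)\prod_{\tau\mid v}\tau(\xi_\tau(z))$ a unit for all central $z\in L_v(F_v)$.
\end{enumerate}
\end{defn}

Hyper-criticality and the Panchishkin condition pass to admissible twists, with the same $R_v$.

\begin{exam}\label{ex:panch}
(a) If $R_v\in\{P,\bar P\}$, then (2) holds for any twist of an unramified $\pi_v$. Condition (3) is automatic, because the connected centre of $M$ acts on $\pi$ by an algebraic Hecke character. So no ordinarity is imposed in this case.

(b) Suppose that $p$ splits completely in $F$ and that $\pi$ is hyper-critical. Then (1) holds for the Borel subgroup defined by the chamber of $\xi_\tau$. Conditions (2) and (3) say that $\pi_v$ is nearly ordinary.
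\end{exam}

\subsection{The modified ratios}
Let $S$ be a finite set of places containing those above $p\infty$ and those where $\pi$ ramifies. The partial $L$-functions $L^S(s,\pi,r_j)$ are meromorphic \cite{Lan}, and
$$L^S(s,\pi_\chi,r_j)=L^S(s+js(\pi),\pi^u,r_j\otimes\chi^j).$$
Fix $s_\pi$ such that, for all $v\notin S$ and all $j$, the eigenvalues on $r_j$ of the Satake parameter of $\pi^u_v$ have absolute value at most $q_v^{js_\pi-1}$. Then $L^S(js,\pi^u,r_j)$ is finite and nonzero for $\Re s>s_\pi$, and the same $s_\pi$ serves for all twists. By unitarity there is a choice depending only on $G$. If $\pi^u$ is tempered outside $S$, one may take $s_\pi=1$.

For hyper-critical $\pi$, and with $\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s)$, the archimedean factor is
$$
 L_\infty(s,\pi,r_j)=\prod_{\tau\in\Sigma}\ \prod_{\alpha\in\Phi_j,\ \langle\xi_\tau,\alpha^\vee\rangle>0}\Gamma_\C(s+\langle\xi_\tau,\alpha^\vee\rangle).
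$$
For a character $\epsilon$ of $F_v^\times$ with conductor exponent $c(\epsilon)$, put
$$
 \cE_v(\epsilon)=q_v^{-c(\epsilon)}\,\frac{L(0,\epsilon)L(0,\epsilon^{-1})}{L(1,\epsilon)L(1,\epsilon^{-1})}.
$$
Up to a factor independent of $\epsilon$, this is the ratio of Tate's gamma factors at $1$ and $0$. Define
\begin{align}
 \cE_p(s,\pi,r_j)&=\prod_{v\mid p}\ \prod_{\alpha\in\Phi_j\cap\Phi(U_v)}\cE_v\bigl((\theta_v\circ\alpha^\vee)|\cdot|_v^s\bigr),\notag\\
 \cL_j(s,\pi)&=\cE_p(s,\pi,r_j)\,\frac{L_\infty(s,\pi,r_j)\,L^S(s,\pi,r_j)}{L_\infty(s+1,\pi,r_j)\,L^S(s+1,\pi,r_j)},\label{eq:Lj}\\
 \cC(s,\pi)&=\prod_{j=1}^m\cL_j(js,\pi).\notag
\end{align}

\emph{From here to the end of Section~\ref{sec:main}, $\pi$ is of cohomological type, is hyper-critical, satisfies the Panchishkin condition, and has $s(\pi)\ge0$.} Everything we prove for $\pi$ then applies to its admissible twists. A \emph{constant} is a nonzero number that is the same for all these twists.

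\section{\bf Kostant classes and the archimedean computation}

\subsection{The coefficient systems}\label{sec:kostant}
Put $\mathbf G=\prod_{\tau\in\Sigma}G$ over $\C\simeq\Qp$, and define $\mathbf M$ and $\mathbf Q$ likewise. Put $\mathbf L=\prod_{v}\prod_{\tau\mid v}L_v$, and define $\mathbf U$ likewise. Gothic letters denote the Lie algebras of these groups. The roots of $\mathbf G$ are the pairs $(\tau,\alpha)$. Let $\Psi^+$ be the positive system for which $\xi=(\xi_\tau)$ is dominant, and let $\rho^+$ be its half-sum. Let $V$ be the irreducible representation of $\mathbf G$ with lowest weight $\lambda=-\xi+\rho^+$, and fix a lowest weight vector $v_0$.

Let $\Psi_Q$ be the set of roots of $\fn_Q$ that lie in $\Psi^+$. It is the set of roots of $\fn_Q\cap\fu$, by Definition~\ref{def:panch}(1). By hyper-criticality, for both choices of $Q$ its cardinality is
$$\ell=\tfrac12[F:\Q]\dim N.$$
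Fix an order on the roots. By Kostant's theorem \cite{Kos}, the cocycle
\begin{equation}\label{eq:kostant}
 \Bigl(\bigwedge_{\beta\in\Psi_Q}X_\beta^*\Bigr)\otimes v_0
\end{equation}
is the lowest weight vector of an irreducible $\mathbf M$-submodule $V_Q\subset C^\ell(\fn_Q,V)$ that injects into cohomology. Its weight is $-\xi+\rho_M-\rho_Q$. The inclusion of $V_Q$ is a cocycle $h_Q\in C^\ell(\fq,\fm;\Hom(V_Q,V))$. We also write
$$h_Q\in\Ext^\ell_{\mathbf Q}(V_Q,V)$$
for its class, an extension of algebraic representations.

Put $Y=V^{\bar{\mathbf U}}$ and $Y_Q=V_Q^{\mathbf M\cap\bar{\mathbf U}}$. These are irreducible $\mathbf L$-modules, and \eqref{eq:kostant} gives
\begin{equation}\label{eq:YQ}
 Y_Q=\det(\fn_Q\cap\fu)^{-1}\otimes Y .
\end{equation}
An admissible twist of type $k$ leaves $\Psi^+$ unchanged. It replaces $V$ by a representation $V_\chi$, and it tensors $V_Q$, $Y$ and $Y_Q$ with $\gamma^{-k}$. We make these identifications, and also $V_{\bar P}=V_P\otimes2\rho_P$, by matching the chosen lowest weight vectors. The $M(F_\infty)$-module $\pi_\infty\delta_Q^{1/2}\otimes V_Q$ is then independent of $Q$ and of the twist.

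\subsection{The exact archimedean scalar}
Let $K_\infty$ be the compact form attached to the Chevalley basis, and put $K_M=K_\infty\cap M(F_\infty)$. Let $b=\frac12[F:\Q]\,|\Phi(B_M)|$. Evaluation at $1$ identifies the complexes
$$C^\bullet(\fg,K_\infty;I_Q(\pi_\infty)\otimes V)=C^\bullet(\fq,K_M;\pi_\infty\delta_Q^{1/2}\otimes V).$$
We use the measure $2\,dx\,dy$ on each complex root subgroup.

\begin{prop}\label{prop:arch}
There is a cocycle $\omega_M\in C^b(\fm,K_M;\pi_\infty\delta_Q^{1/2}\otimes V_Q)$, independent of $Q$ and of admissible twists, which has nonzero class and vanishes on the centre of $\fm$, such that the cocycles $\omega_Q=h_Q\wedge\omega_M$ satisfy
$$
 J_\infty(s)\,\omega_P=\pm\,c_\infty(s)\,\omega_{\bar P},\qquad
 c_\infty(s)=\prod_j\frac{L_\infty(js,\pi,r_j)}{L_\infty(js+1,\pi,r_j)} .
$$
The sign is a constant.
\end{prop}

\begin{proof}
It suffices to treat one place $\{\tau,\bar\tau\}$. Let $\tilde\xi=(\xi_\tau,w_M\xi_{\bar\tau})$ be the inducing character. Put $\tilde v=(1,\dot w_M)v_0$, with a pinned representative $\dot w_M$. Let $\Phi^+_\tau$ be the positive system of $\xi_\tau$. By hyper-criticality, the roots that are positive on $\tilde\xi$ are $(\tau,\alpha)$ and $(\bar\tau,-\alpha)$, for $\alpha\in\Phi_\tau^+$.

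For any Borel subgroup $B\supset T$ of $G$, let $h_B=(\bigwedge X_\beta^*)\otimes\tilde v$, where $\beta$ runs over the roots of $B\times B$ that are positive on $\tilde\xi$. This is a Kostant cocycle, and its weight is opposite to that of $\tilde\xi\delta_B^{1/2}$. Extended by zero on the torus, it is therefore the value at $1$ of a cocycle
$$\omega_B\in C^{|\Phi_\tau^+|}(\fg,K_\infty;\Ind_B^G(\tilde\xi)\otimes V)$$
with nonzero class \cite[III.2.5, III.3.3]{BW}. Define $\omega_M$ by the same recipe for $M$, $B_M$ and $V_Q$. Comparing values at $1$ gives $\omega_Q=\pm\omega_{B_MN_Q}$. This sign and those below depend only on $\Psi^+$, the pinning and the order of the roots.

Modulo $\fk$, the vectors $X_{(\tau,\alpha)}$ and $X_{(\bar\tau,-\alpha)}$ agree up to sign. Call the image of the first one $X'_\alpha$. For each $\alpha\in\Phi^+_\tau$, exactly one of the two is a root vector of $B\times B$. Hence, \emph{for every $B$}, the functional $h_B$ on $\bigwedge^{|\Phi_\tau^+|}(\fg/\fk)\otimes V^*$ is, up to sign, the coordinate along the weight vector
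$$
 \mathbf e=\Bigl(\bigwedge_{\alpha\in\Phi_\tau^+}X'_\alpha\Bigr)\otimes\tilde v^* .
$$
The weight of $\mathbf e$ for the compact torus is $\xi_\tau-w_M\xi_{\bar\tau}$. It is the highest weight of this $K_\infty$-module and has multiplicity one. So in the compact picture $\omega_B$ is independent of $B$ up to sign. It takes values in the $K_\infty$-type of that highest weight, which occurs once in $\Ind_B^G(\tilde\xi)$.

Now factor $J_\infty(s)$ through a chain of adjacent Borel subgroups from $B_MN$ to $B_M\bar N$. There is one step for each $\alpha\in\Phi(N)$, and it acts on our $K_\infty$-type by a scalar. To compute the scalar, apply the step to the section whose value at $k\in K_\infty$ is the $\mathbf e$-coordinate of $k\mathbf e$, and evaluate at $1$. On the root $\SL_2$ this section is the extremal vector of the lowest $\mathrm{SU}(2)$-type with value $1$ at the identity. For $\alpha\in\Phi_j$, the rank-one computation of \cite{Duf} (see the proof of \cite[Proposition~6.10]{RZ}) gives
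$$
 \int_\C(1+|z|^2)^{-a-1}\,2\,dx\,dy=\frac{\Gamma_\C(a)}{\Gamma_\C(a+1)},\qquad
 a=js+\max\{\langle\xi_\tau,\alpha^\vee\rangle,\langle w_M\xi_{\bar\tau},\alpha^\vee\rangle\}.
$$
Since $w_M$ permutes $\Phi_j$, the product of these scalars is the asserted one.
\end{proof}

\section{\bf Boundary cycles and Eisenstein series}

\subsection{The cycles}
For $H\in\{G,Q,M\}$ and a neat level $K\subset H(\A_f)$, put
$$X_H=H(F)\backslash H(\A)/(K_\infty\cap H(F_\infty))K.$$
Let $\cH^i(H,\cdot)$ be the direct limit over $K$ of $H^i_c(X_H,\cdot)$. The function $y=\log|\gamma|$ splits $X_M$ as $\R\times X_M^1$. On $X_G$ and $X^1_M$, cohomology with compact support is computed by rapidly decreasing forms, and cohomology without support by forms of moderate growth \cite{Bor}.

Fix a smooth function $\vartheta$ on $\R$ that equals $0$ near $-\infty$ and $1$ near $+\infty$. Cusp forms are rapidly decreasing, so we obtain an equivariant map
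$$
 x_Q\colon\pi_f\delta_Q^{1/2}\longrightarrow\cH^{b+1}(M,V_Q),\qquad u\longmapsto[\,d\vartheta(y)\wedge(\omega_M\otimes u)\,].
$$
Poincar\'e duality for relative Lie algebra cohomology \cite[Chapter~I]{BW} gives a cocycle $\omega_M^\vee$ of degree $\dim X^1_M-b$ for the dual module, which pairs nontrivially with $\omega_M$. Pairing with $\omega^\vee_M\otimes\pi_f^\vee$ shows that $x_Q$ is injective.

The projection $X_Q\to X_M$ is proper, and we pull classes back along it without comment. The covering $\widetilde X_Q=Q(F)\backslash G(\A)/K_\infty K$ of $X_G$ is a disjoint union of spaces $X_Q$, indexed by $g\in Q(\A_f)\backslash G(\A_f)/K$. Given $\varphi\in I_Q(\pi_f)^K$, put the class $h_Q\cup x_Q(\varphi(g))$ on the piece indexed by $g$, and push forward to $X_G$. This defines an equivariant map
$$
 z_Q\colon I_Q(\pi_f)\longrightarrow\cH^q(G,V),\qquad q=b+\ell+1 .
$$
The extension $h_Q$ is represented in de Rham cohomology by the cocycle $h_Q$. So for every closed $V^*$-valued form $\Omega$ of moderate growth on $X_G$,
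\begin{equation}\label{eq:pairing}
 \langle z_Q(\varphi),\Omega\rangle=\pm\int_{\widetilde X_Q}d\vartheta(y_Q)\wedge(\omega_Q\otimes\varphi)\wedge\Omega,
\end{equation}
with a constant sign. Here $y_Q$ extends $y$ by the Iwasawa decomposition for $Q$.

\subsection{The relation between the two cycles}

\begin{prop}\label{prop:relation}
The operator $J_f(s)$ is holomorphic at $s=0$, and there is a constant $c$ such that
$$z_P(\varphi)=c\cdot c_\infty(0)\,z_{\bar P}(J_f(0)\varphi)\qquad(\varphi\in I_P(\pi_f)).$$
Moreover, $z_{\bar P}$ is injective.
\end{prop}

\begin{proof}
We use the basic theory of cuspidal Eisenstein series \cite[Chapter~IV]{MW}. If $s(\pi)=0$, the series induced from $\pi\otimes|\gamma|^s$ are holomorphic at $s=0$. If $s(\pi)>0$, the leading coefficient at a pole would be square-integrable. It would thus generate a unitary representation with infinitesimal character $\xi$, and $-w_M\xi_{\bar\tau}$ would be Weyl conjugate to $\xi_\tau$. These weights lie in the same open chamber, so they would be equal, contrary to \eqref{eq:purity}. Hence the Eisenstein series and their constant terms are holomorphic at $s=0$. Since $c_\infty(0)$ is finite and nonzero, $J_f(s)$ is holomorphic there.

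The form $\Eis(\omega_P\otimes\varphi)$ is closed. Consider
$$
 E=\Eis(\omega_P\otimes\varphi)-\sum_{P(F)\backslash G(F)}\vartheta(y_P)\,\omega_P\otimes\varphi
 -\sum_{\bar P(F)\backslash G(F)}\vartheta(-y_{\bar P})\,J(0)(\omega_P\otimes\varphi).
$$
We may take $\vartheta'$ to be supported far to the right. As $P$ is maximal and $\pi$ is cuspidal, $E$ is then an average of Arthur's truncations of the Eisenstein series, so it is rapidly decreasing \cite[Lemma~1.4]{Art}. The form $dE$ is given by the last two sums with $\vartheta$ replaced by $d\vartheta$, and it is also rapidly decreasing. Thus $\int_{X_G}dE\wedge\Omega=0$ for every closed $\Omega$ of moderate growth. Unfold the two sums, and apply \eqref{eq:pairing} and Proposition~\ref{prop:arch}. The relation follows by Poincar\'e duality on $X_G$.

For the last assertion, note that the exponent of $\pi^\vee$ lies in the closed positive chamber of $\bar P$. The first paragraph therefore applies to Eisenstein series induced from $(\bar P,\pi^\vee)$. Let $h^\vee$ be the Kostant class for $H^\bullet(\fn_{\bar P},V^*)$ that is Poincar\'e dual to $h_{\bar P}$. In \eqref{eq:pairing} with $Q=\bar P$, take
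$$\Omega=\Eis\bigl((h^\vee\wedge\omega_M^\vee)\otimes\varphi^\vee\bigr),\qquad\varphi^\vee\in I_{\bar P}(\pi_f^\vee).$$
Only the constant term of $\Omega$ along $\bar P$ contributes. Its first summand is the inducing form, which gives a nonzero multiple of the perfect pairing between $I_{\bar P}(\pi_f)$ and $I_{\bar P}(\pi_f^\vee)$. If $P$ is self-associate there is a second summand, induced from $w\pi^\vee$ for a Weyl element $w$ outside the Weyl group of $M$. As $\xi$ is regular, its class comes from a Kostant constituent other than that of $h^\vee$ \cite[III.3.3]{BW}. Such a constituent pairs to zero with $V_{\bar P}$ along $\bar N$. Hence $z_{\bar P}$ is injective.
\end{proof}

\section{\bf Ordinary parts and intertwining operators at \texorpdfstring{$p$}{p}}

In this section and the next, $G$, $M$, $Q$ and $T$ also denote their groups of points over $F\otimes\Q_p$. Put $R=LU=\prod_{v\mid p}R_v(F_v)$ and $\sigma=\bigotimes_v\sigma_v$. Let $I$ be the principal congruence subgroup of level $p^a$, where $a\ge2$ is so large that $\sigma^{L\cap I}\ne0$. Let $I_n\subset I$ consist of the elements that lie in $\bar R$ modulo $p^{a+n}$. For any subgroup $H$ put $H_n=H\cap I_n$, so that $I_n=U_nL_0\bar U_0$. On unipotent groups we normalize measures by $\vol(H_0)=1$. Fix a central element $t\in L$ with $tU_nt^{-1}\subset U_{n+1}$ for all $n$.

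\subsection{Jacquet modules}
For $t'\in T$ put
$$\langle\xi,t'\rangle=\sum_{v\mid p}\sum_{\tau\mid v}\val\tau(\xi_\tau(t'_v)).$$
The \emph{ordinary part} of a Jacquet module along $R$, or along $M\cap R$, is the sum of the generalized eigenspaces of $t$ whose eigenvalues have valuation $-\langle\xi,t\rangle$. Since $\xi$ is regular and positive on the roots of $\mathbf U$, every $w$ in the Weyl group $W_{\mathbf G}$ satisfies
\begin{equation}\label{eq:max}
 \langle w\xi,t\rangle\le\langle\xi,t\rangle,\qquad\text{with equality if and only if }w\in W_{\mathbf L}.
\end{equation}
Put $R_Q=(M\cap R)N_Q$. This is a parabolic subgroup with Levi subgroup $L$, and $I_Q(\pi_p)\subset\Ind_{R_Q}^G\sigma$.

\begin{lemma}\label{lem:slope}
In the Bruhat filtration of the Jacquet module of $\Ind_{R_Q}^G\sigma$ along $R$, the piece $\sigma$ attached to the cell $R_QR$ is ordinary. All other pieces have zero ordinary part.
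\end{lemma}

\begin{proof}
Let $\epsilon$ be an exponent of $\pi_p$ along a parabolic subgroup $R'=L'U'\supset T$ of $M$. Let $t'$ be central in $L'$, with $|\alpha(t')|\le1$ for the roots of $U'$. We first claim that
\begin{equation}\label{eq:newton}
 \val\epsilon(t')\ge-\max_{w\in W_{\mathbf M}}\langle w\xi,t'\rangle .
\end{equation}
After conjugation we may assume that $R'$ is standard. Let $\lambda'=-\xi+\rho_M-\rho_P$ be the lowest weight of $V_P$. Then $\lambda'(t')^{-1}t'$ preserves a lattice in $V_P$ that is stable under $M_0$ and is the sum of its weight spaces. So for a small principal congruence subgroup $K'$, the operator $\lambda'(t')^{-1}[K't'K']$ preserves a lattice in $H_c^{b+1}(X_M,V_P)$. By the injectivity of $x_P$ and \cite[\S4.1]{Cas}, one of its eigenvalues is $(\lambda'^{-1}\delta_{R'}^{-1/2}\delta_P^{1/2}\epsilon)(t')$. This number has valuation $\langle\xi,t'\rangle+\val\epsilon(t')$, which proves \eqref{eq:newton}.

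The piece $\sigma$ is ordinary by Definition~\ref{def:panch}(3). By the geometric lemma \cite[2.12]{BZ}, any other piece is attached to a Weyl element $w\notin W_L$. The eigenvalues of $t$ on it are the numbers $\epsilon(t')$, where $t'=wtw^{-1}$ and $\epsilon$ is an exponent of $\sigma$ along $L\cap wRw^{-1}$. Now $\sigma$ is a quotient of the Jacquet module of $\pi_p$ along $M\cap R$. So $\epsilon$ is an exponent of $\pi_p$ along $(L\cap wRw^{-1})(M\cap U)$, and \eqref{eq:newton} applies to $t't^n$ for large $n$. By \eqref{eq:max}, the maximum is then attained on $W_{\mathbf L}$. Subtracting $n\val\epsilon(t)=-n\langle\xi,t\rangle$, we get
$$
 \val\epsilon(t')\ge-\max_{w'\in W_{\mathbf L}}\langle w^{-1}w'\xi,t\rangle>-\langle\xi,t\rangle,
$$
again by \eqref{eq:max}.
\end{proof}

For $\varphi\in I_Q(\pi_p\otimes|\gamma|^s)$ put $A_Q(s)\varphi=(J_{R|R_Q}\varphi)(1)\in\sigma$.

\begin{lemma}\label{lem:local}
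\begin{enumerate}
\item $A_Q(s)$ is holomorphic at $s=0$. Its value factors through the projection to the ordinary part of the Jacquet module along $R$, and is injective on that part.
\item There is a constant $c$ such that $A_{\bar P}(s)J_p(s)=c\,\prod_j\cE_p(js,\pi,r_j)\,A_P(s)$.
\item If $\varphi$ is supported on $QI_n$ and fixed by $U_n$, then $A_Q(s)\varphi=\vol((U\cap\bar N_Q)_n)\,\varphi(1)(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ vary among its unramified twists. For a generic twist, $\varphi\mapsto(J_{R|R_Q}\varphi)(1)$ is the projection of the Jacquet module onto the piece attached to $R_QR$; this is how the operator is continued in \cite[IV.1]{Wal}. By Lemma~\ref{lem:slope}, the eigenvalue of $t$ on this piece stays distinct from the other eigenvalues near the trivial twist. So the projection is holomorphic there. Part (1) follows, since the Jacquet functor is exact.

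We have $J_p=J_{R_{\bar P}|R}J_{R|R_P}$, because the two factors reverse the disjoint sets of roots $\Phi(N\cap U)$ and $\Phi(N\cap\bar U)$. The composite $J_{R|R_{\bar P}}J_{R_{\bar P}|R}$ is a scalar. It can be computed on the principal series of $\bigotimes\theta_v$, where it is the product over $\alpha\in\Phi(N\cap U)$ of the corresponding scalars for $\SL_2$ \cite[IV.3]{Wal}. Up to the normalization of measures, these are the numbers $\cE_v((\theta_v\circ\alpha^\vee)|\cdot|^{js})$, $\alpha\in\Phi_j$; see \cite[Chapter~5]{Sha}. This proves (2).

In (3), the integrand defining $A_Q(s)\varphi$ is supported on $(U\cap\bar N_Q)_n$ and is constant there.
\end{proof}

\subsection{Ordinary cohomology}
We recall Hida's theory \cite{Hid} in the form we need. Fix a tame level $K^p$, and give $X_G$ the level $K^pI$. For a compact $\cO[[L_0]]$-module $Y'$, inflated to $\bar R_0$, put
$$
 \cD(Y')=\cO[[I]]\,\widehat\otimes_{\cO[[\bar R_0]]}\,Y'=\cO[[U_0]]\,\widehat\otimes\,Y'.
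$$
The rule $t\cdot([u]\otimes y')=[tut^{-1}]\otimes y'$ extends the action of $I$ to the semigroup generated by $I$ and $t$. This gives a Hecke operator $\mathsf U=[ItI]$ on $H^i_c(X_G,\cD(Y'))$. By the Borel--Serre compactification, these groups are computed by a bounded complex whose terms are finite sums of copies of $\cD(Y')$. So they commute with inverse limits of finite coefficient modules, and the projector $e=\lim\mathsf U^{n!}$ exists.

Fix an $L_0$-stable $\cO$-lattice $Y_\cO\subset Y$. For an admissible character $\chi$ of $\Gamma$, put
$$
 \cD_\Lambda=\cD\bigl(Y_\cO\otimes\Lambda(\kappa^{-1}\circ\gamma)\bigr),\qquad
 \cD_\chi=\cD\bigl(Y_\cO\otimes(\hat\chi^{-1}\circ\gamma)\bigr).
$$
In the second module we adjoin the values of $\hat\chi$ to $\cO$. For large $n$, the character $\chi_p\circ\gamma$ of $L_0$ extends to a character $\chi_n$ of $I_n$ that is trivial on $U_n$ and $\bar U_0$. Since $Y\otimes\gamma^{-k}\subset V_\chi$, we have a map
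\begin{equation}\label{eq:level}
 \cD_\chi\longrightarrow V_\chi\otimes\Ind_{I_n}^I\chi_n^{-1},\qquad[g]\otimes y'\longmapsto gy'\otimes[g].
\end{equation}
By Shapiro's lemma, it sends a class $Z\in H^i_c(X_G,\cD_\chi)$ to a $\chi_n$-eigenvector $Z_n\in\cH^i(G,V_\chi)$ for $I_n$. We call $Z_n$ the \emph{component of level $n$}. One has $Z_n=\sum_{u\in U_n/U_{n+1}}uZ_{n+1}$. So the image $\spe(Z)$ of $\vol(U_n)^{-1}Z_n$ in the Jacquet module along $R$ is independent of $n$.

\begin{lemma}\label{lem:hida}
\begin{enumerate}
\item The $\Lambda$-modules $\mathbf H^i=eH^i_c(X_G,\cD_\Lambda)$ are finitely generated. There is a nonzero $f\in p\Lambda$ such that every $\mathbf H^i[1/f]$ is free, and its fibre at any $\chi$ with $f(\chi)\ne0$ is $eH_c^i(X_G,\cD_\chi)[1/p]$.
\item The map $\spe$ intertwines $e$ with the projection to the ordinary part. It identifies $eH^i_c(X_G,\cD_\chi)\otimes\Qp$ with the $(\chi_p\circ\gamma)$-eigenspace for $L_0$ in the ordinary part of the Jacquet module of $\cH^i(G,V_\chi)^{K^p}$.
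\end{enumerate}
Part (2) also holds for $(M,M\cap R,V_Q)$, with the ordinary part measured after twisting by $\delta_Q^{-1/2}$.
\end{lemma}

\begin{proof}
If $Y'$ is finite, then $\cD(Y')$ is the limit of its quotients $\cO[U_0/U_n]\otimes Y'$ for large $n$, and $t$ kills the kernels of the transition maps. So $eH^i_c(X_G,\cD(Y'))$ is finite. The module $\cD_\Lambda$ is topologically free over $\Lambda$. The long exact sequences for a regular system of parameters, together with Nakayama's lemma for compact modules, now give finite generation. Choose $f$ so that all $\mathbf H^i[1/f]$ are free. After extending $\cO$, the kernel of $\hat\chi$ on $\Lambda$ is generated by a regular sequence. Its long exact sequences identify the fibres. This proves (1).

For (2) we may change $Y_\cO$ by an isogeny. So assume that $Y_\cO\otimes\gamma^{-k}$ is the lowest graded piece of an $I$-stable lattice in $V_\chi$ that is graded by the weights of the centre of $\mathbf L$. Let $t$ act on this lattice by $\lambda(t)^{-1}t$, where $\lambda$ is now the lowest weight of $V_\chi$. Then \eqref{eq:level} is a $t$-equivariant map of compact modules. On both sides the powers of $t$ converge uniformly to a projector onto a copy of $Y_\cO$, and \eqref{eq:level} identifies the two copies. So $t$ is topologically nilpotent on the kernel and the cokernel, and \eqref{eq:level} is an isomorphism on ordinary cohomology.

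At level $I_n$ the operator $\mathsf U$ becomes $\lambda(t)^{-1}\sum_{u\in U_n/tU_nt^{-1}}ut$. The part of the $\chi_n$-eigenspace on which it is invertible maps isomorphically onto the $L_0$-eigenspace of the Jacquet module \cite[\S4.1]{Cas}. There it acts as $(\lambda^{-1}\delta_R^{-1/2})(t)\cdot t$, and the scalar has valuation $\langle\xi+k\gamma,t\rangle$. This proves (2). The proof for $M$ is the same.
\end{proof}

\section{\bf Main theorem}\label{sec:main}

\subsection{The interpolation theorem}

\begin{thm}\label{thm:main}
Let $\pi$ be a cuspidal representation of $M(\A)$ of cohomological type. Assume that $\pi$ is hyper-critical, that $s(\pi)\ge0$, and that $\pi$ satisfies the Panchishkin condition at $p$. Let $\Gamma\simeq\Z_p^d$ be a quotient of the id\`ele class group of $F$. Then, for $\cO$ large enough, there are $\mu,\nu\in\cO[[\Gamma]]$ with $\nu\ne0$ that have the following property. For every admissible character $\chi$ of $\Gamma$, the function $\cC(s,\pi_\chi)$ is holomorphic at $s=0$, and
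$$\mu(\chi)=\cC(0,\pi_\chi)\,\nu(\chi).$$
\end{thm}

\subsection{Strategy of the proof}
We construct classes $Z_P,Z_{\bar P}\in\mathbf H^q[1/p]$ that specialize to the cycles $z_P$ and $z_{\bar P}$. The difficulty is that the Kostant class $h_Q$ takes values in $V_\chi$, whose dimension varies with $\chi$. In \S\ref{sec:universal} we replace it by a single extension class with values in measures. In \S\ref{sec:cycles} we show that this class recovers every $h_Q$, with an exact constant. In \S\ref{sec:completion} we compare $Z_P$ and $Z_{\bar P}$ at each admissible character.

\subsection{A Kostant class with values in measures}\label{sec:universal}
Fix $Q$. In this subsection and the next, write $N$ for $N_Q$, and put
$$
 N^+=N\cap U,\qquad N^-=N\cap\bar U,\qquad H=(M\cap\bar R)N,\qquad H'=(M\cap\bar R)N^-=Q\cap\bar R .
$$
The group $N_0^+$ has dimension $\ell$ and acts simply transitively on $H_0/H'_0=N_0/N_0^-$. Put $\cA=\Z_p[[H_0/H_0']]$. All group cohomology below is continuous.

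\begin{lemma}\label{lem:gysin}
One has $H^i(N_0,\cA)=0$ for $i<\ell$. Restriction and augmentation give isomorphisms
$$H^\ell(N_0,\cA)\simeq H^\ell(N_0^+,\cA)\simeq H^\ell(N^+_0,\Z_p)\simeq\Z_p.$$
The group $H_0$ acts on $H^\ell(N_0,\cA)$ through the character $\det(\fn_Q\cap\fu)^{-1}$ of $L_0$.
\end{lemma}

\begin{proof}
The last two isomorphisms follow from Poincar\'e duality for the nilpotent group $N_0^+$. For the vanishing and the first isomorphism, choose a central series of $N_0$ whose successive quotients are root subgroups, and argue by induction on its length. Let $C\simeq\Z_p^r$ be its last term.

If $C\subset N_0^+$, then $\cA$ is topologically free over $\Z_p[[C]]$. So $H^\bullet(C,\cA)$ is concentrated in degree $r$, where it is the analogue of $\cA$ for $N_0/C$. The Hochschild--Serre sequences for $N_0$ and $N_0^+$ reduce the claim to $N_0/C$, with $\ell-r$ in place of $\ell$. If $C\subset N_0^-$, then $C$ acts trivially on $\cA$, and each $H^j(C,\cA)$ is a sum of copies of $\cA$. By induction, $H^i(N_0,\cA)$ vanishes for $i<\ell$, and inflation from $N_0/C$ is an isomorphism in degree $\ell$. The claim follows in this case too.

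Augmentation thus embeds $H^\ell(N_0,\cA)$ in $H^\ell(N_0,\Q_p)$. This is the cohomology of the Lie algebra of $N$ \cite[V.2.4]{Laz}, so $M\cap\bar R$ acts on it algebraically. The unipotent radical therefore acts trivially on our line. The action of $L_0$ is read off by restricting to $N_0^+$.
\end{proof}

Let $Y_{Q,\cO}\subset Y_Q$ correspond to $Y_\cO$ under \eqref{eq:YQ}. Fix a generator of $H^\ell(N_0,\cA)$. By Lemma~\ref{lem:gysin}, its product with the identification $Y_{Q,\cO}\to Y_\cO$ is invariant under $H_0$. Since the cohomology of $N_0$ vanishes in lower degrees, it defines a class
$$
 \eta\in H^\ell\bigl(H_0,\Hom(Y_{Q,\cO},\cA\otimes Y_\cO)\bigr).
$$
Put
$$
 \cD_M=\cO[[Q_0]]\otimes_{\cO[[H_0]]}Y_{Q,\cO},\qquad \cD_Q=\cO[[Q_0]]\otimes_{\cO[[H'_0]]}Y_\cO .
$$
Inducing from $H_0$ to $Q_0$, we regard $\eta$ as an element of $\Ext^\ell(\cD_M,\cD_Q)$ in the category of compact $\cO[[Q_0]]$-modules. The module $\cD_M$ is inflated from $M_0$, and it is the coefficient module for $(M,M\cap R,V_Q)$ in Lemma~\ref{lem:hida}. Since $\kappa\circ\gamma$ is a character of all of $Q_0$, there is a natural $Q_0$-equivariant map
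\begin{equation}\label{eq:incl}
 \cD_Q\,\widehat\otimes\,\Lambda(\kappa^{-1}\circ\gamma)\longrightarrow\cD_\Lambda .
\end{equation}

\subsection{The \texorpdfstring{$\Lambda$}{Lambda}-adic cycles}\label{sec:cycles}
Fix $0\ne\zeta\in\sigma^{L_0}$. Lift it to an $L_0$-fixed ordinary vector $\tilde\zeta$ in the Jacquet module of $\pi_p$ along $M\cap R$. Let $\zeta_n\in\pi_p^{M_n}$ be Casselman's canonical lift of $\vol((M\cap U)_n)\tilde\zeta$. As an element of $\Ind_{M\cap R}^M\sigma$, it satisfies
$$\zeta_n(1)=\vol((M\cap U)_n)\,\zeta.$$
Write $\pi^p$ for the part of $\pi_f$ away from $p$. For $u\in\pi^p$, Lemma~\ref{lem:hida}(2) for $M$ gives a unique class
$$\mathbf x_Q(u)\in eH^{b+1}_c(X_M,\cD_M)\otimes\Qp$$
whose component of level $n$ is $x_Q(u\otimes\zeta_n)$ for all $n$.

Let $K^p$ be a principal congruence subgroup, and let $\varphi^p\in I_Q(\pi^p)^{K^p}\otimes_\cO\Lambda$. We view $\varphi^p$ as a function on $G(\widehat{\cO}_F^{\,p})$. A character $\chi$ of $\Gamma$ is unramified outside $p$, so $\varphi^p$ specializes to the restriction of a unique $\varphi^p_\chi\in I_Q(\pi^p_\chi)$. The function $\kappa\circ\gamma$ is a section of the local system $\Lambda(\kappa^{-1}\circ\gamma)$ on $X_Q$. For each $g\in Q(\widehat\cO_F^{\,p})\backslash G(\widehat\cO^{\,p}_F)/K^p$, put the class
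$$
 (\kappa\circ\gamma)\cup\eta\cup\mathbf x_Q(\varphi^p(g))
$$
on the piece of $\widetilde X_Q$ indexed by $g$ away from $p$ and by $1$ at $p$. Apply \eqref{eq:incl}, push forward to $X_G$, and sum over $g$. After enlarging $\cO$, we obtain a class $Z_Q(\varphi^p)\in H_c^q(X_G,\cD_\Lambda)[1/p]$.

For admissible $\chi$ and large $n$, let $\varphi_{Q,n}\in I_Q(\pi_{\chi,p})$ be the $\chi_n$-eigenvector for $I_n$ that is supported on $QI_n$ and has value $\vol(N_n^+)\zeta_n$ at $1$. By Lemma~\ref{lem:local}(3), for both choices of $Q$,
\begin{equation}\label{eq:normal}
 A_Q(s)\varphi_{Q,n}=\vol(U_n)\,\zeta .
\end{equation}

\begin{prop}\label{prop:special}
There is a constant $a_Q$ with the following property. For every admissible character $\chi$ of $\Gamma$ and all large $n$, the specialization of $Z_Q(\varphi^p)$ at $\chi$ has component of level $n$ equal to
$$a_Q\,z_Q(\varphi^p_\chi\otimes\varphi_{Q,n}),$$
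where $z_Q$ is formed for $\pi_\chi$.
\end{prop}

\begin{proof}
Let $k$ be the type of $\chi$, and put $V'=V_\chi\otimes\gamma^k$. This representation of $\mathbf Q$ contains $Y$, and the Kostant class $h_Q$ of $\pi_\chi$ lies in $\Ext^\ell_{\mathbf Q}(V_Q,V')$. The section $\kappa\circ\gamma$ specializes to $\hat\chi\circ\gamma$. Cup product with it takes $x_Q$ for $\pi$ to $x_Q$ for $\pi_\chi$, so we may set this factor aside.

By Shapiro's lemma, the component of level $n$ of the remaining class is obtained by passing to level $Q_n$ and applying
$$
 \cD_Q\longrightarrow\cO[[Q_n]]\otimes_{\cO[[H'_0]]}Y_\cO\longrightarrow V' .
$$
The first arrow restricts measures to $Q_n$, and the second is the action map. By Mackey's formula, the composite of $\eta$ with this map equals the restriction map $\cD_M\to\cO[[Q_n]]\otimes_{\cO[[H_n]]}Y_{Q,\cO}$ followed by a class
$$
 \eta_n\in H^\ell(H_n,\Hom(Y_Q,V')).
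$$
Explicitly, $\eta_n$ is the image of $\eta|_{H_n}$ under $\cA\otimes Y_\cO\to\Z_p[[N_n/N_0^-]]\otimes Y_\cO\to V'$. The restriction of $h_Q$ to $H_n$ and to $Y_Q\subset V_Q$ lies in the same group. We claim that
\begin{equation}\label{eq:claim}
 \eta_n=a_Q\vol(N_n^+)\,h_Q|_{Y_Q}.
\end{equation}
Granting this, the class on each piece is $a_Q\vol(N_n^+)\,h_Q\cup x_Q(\varphi_\chi^p(g)\otimes\zeta_n)$, which proves the proposition.

We first show that the group containing $\eta_n$ has dimension at most one. By \cite[V.2.4]{Laz} it embeds in
$$H^\ell\bigl(\fl\oplus\fu',\Hom(Y_Q\otimes\gamma^{-k},V_\chi)\bigr),\qquad\fu'=(\fm\cap\bar\fu)\oplus\fn_Q.$$
Here $\fl\oplus\fu'$ is a parabolic subalgebra of $\fg$, and the roots of $\fu'$ that lie in $\Psi^+$ form the set $\Psi_Q$. By Kostant's theorem, the constituents of $H^\bullet(\fu',V_\chi)$ have distinct infinitesimal characters for $\fl$, and $Y_Q\otimes\gamma^{-k}$ occurs in degree $\ell$. Only this constituent contributes to the Hochschild--Serre sequence. In total degree $\ell$ it contributes the line $\mathrm{End}_\fl(Y_Q)$.

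Now restrict both classes to $N_n^+$, and project $V'$ onto $Y$ along the other weights of the centre of $\mathbf L$. This projection is invariant under $N^+$. By \eqref{eq:kostant}, $h_Q$ becomes the nonzero class $(\bigwedge_{\Psi_Q}X_\beta^*)\otimes\mathrm{id}$. The class $\eta_n$ becomes $o_n\otimes\mathrm{id}$ for some $o_n\in H^\ell(N_n^+,\Z_p)$. By Shapiro's lemma, the corestriction of $o_n$ to $N_0^+$ is the generator $o_0$ coming from our generator of $H^\ell(N_0,\cA)$. Hence $o_n=\vol(N_n^+)\,o_0|_{N_n^+}$. Under Lazard's isomorphism $o_0=a_Q\bigwedge_{\Psi_Q}X^*_\beta$, where $a_Q\ne0$ depends on neither $\chi$ nor $n$. This proves \eqref{eq:claim}.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:main}}\label{sec:completion}

\begin{proof}
We first choose the tame vectors. Outside $S$ take the spherical vectors. Let $v\in S$ be finite and prime to $p$. Choose $\varphi_v\in I_P(\pi_v)$ supported on $P(F_v)\bar N(\cO_{F_v})$, with nonzero integral over $\bar N(F_v)$. Twist $\pi_v$ by the unramified character with $\varpi_v\mapsto z$, composed with $\gamma$. In the compact picture, $J_v\varphi_v$ is then a rational function of $z$ with values in a finite-dimensional space \cite[IV.1]{Wal}. Its value at $1\in G(F_v)$ is nonzero and independent of $z$. Let $d_v\in\C[z^{\pm1}]$ be its least common denominator. Then
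$$\varphi'_v(z)=d_v(z)\,J_v\varphi_v$$
is a Laurent polynomial with no zero in $\C^\times$. Put
$$
 \varphi^p=\bigotimes_v\varphi_v,\qquad\varphi'^p=\bigotimes_v\varphi_v'(\kappa(\varpi_v)),\qquad
 Z_P=eZ_P(\varphi^p),\qquad Z_{\bar P}=eZ_{\bar P}(\varphi'^p).
$$
For suitable $K^p$ and $\cO$, both classes lie in $\mathbf H^q[1/p]$.

Let $\chi$ be an admissible character of $\Gamma$, and let $n$ be large. Put $z_v=\chi_v(\varpi_v)q_v^{-s}$ and
$$D(s)=\cC(s,\pi_\chi)\prod_vd_v(z_v)^{-1}.$$
The Gindikin--Karpelevich formula \cite{Lan}, Lemma~\ref{lem:local}(2) and \eqref{eq:normal} give
\begin{equation}\label{eq:final}
 c_\infty(s)\,(1\otimes A_{\bar P}(s))\,J_f(s)(\varphi^p_\chi\otimes\varphi_{P,n})
 =c\,D(s)\Bigl(\bigotimes_v\varphi'_v(z_v)\Bigr)\otimes\vol(U_n)\zeta,
\end{equation}
with a constant $c$. The left side is holomorphic at $s=0$, by Proposition~\ref{prop:relation} and Lemma~\ref{lem:local}(1). The vector on the right does not vanish. So $D(s)$, and hence $\cC(s,\pi_\chi)$, is holomorphic at $s=0$.

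By \eqref{eq:final}, \eqref{eq:normal} and Lemma~\ref{lem:local}(1), the two vectors
$$
 c_\infty(0)\,J_f(0)(\varphi^p_\chi\otimes\varphi_{P,n})\qquad\text{and}\qquad c\,D(0)\,\varphi'^p_\chi\otimes\varphi_{\bar P,n}
$$
have the same image in the ordinary part of the Jacquet module. Moreover, the image of $\varphi'^p_\chi\otimes\varphi_{\bar P,n}$ there is nonzero. Apply $z_{\bar P}$, which remains injective on Jacquet modules. Propositions~\ref{prop:relation} and~\ref{prop:special} and Lemma~\ref{lem:hida}(2) then give
\begin{equation}\label{eq:prop}
 Z_P(\chi)=c'\,D(0)\,Z_{\bar P}(\chi),\qquad Z_{\bar P}(\chi)\neq0
\end{equation}
in $eH^q_c(X_G,\cD_\chi)\otimes\Qp$, with a constant $c'$.

Let $f$ be as in Lemma~\ref{lem:hida}(1). Characters of finite order are admissible, so $f(\chi)\ne0$ for some admissible $\chi$. By \eqref{eq:prop}, $Z_{\bar P}$ is therefore nonzero in the free module $\mathbf H^q[1/f]$. Choose a linear form $l$ on this module with $l(Z_{\bar P})\ne0$, and put
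$$
 \nu=f^r\,l(Z_{\bar P}),\qquad\mu=c'^{-1}f^r\,l(Z_P)\prod_vd_v(\kappa(\varpi_v)).
$$
For large $r$ and $\cO$, both lie in $f\Lambda$. If $f(\chi)\ne0$, the required identity follows from \eqref{eq:prop}. If $f(\chi)=0$, both of its sides vanish.
\end{proof}

\section{\bf Individual \texorpdfstring{$L$}{L}-functions and non-vanishing}

\subsection{Separating the factors}

\begin{thm}\label{thm:single}
In Theorem~\ref{thm:main}, suppose that the $\Z_p^d$-extension contains the cyclotomic one, and that some admissible character $\chi_1$ of $\Gamma$ has $s(\pi_{\chi_1})>s_\pi$. Then for each $j$ there are nonzero $\mu_j,\nu_j\in\cO[[\Gamma]]$ such that, for every admissible character $\chi$ of $\Gamma$ with $\mu_j(\chi)\nu_j(\chi)\ne0$, the function $\cL_j(s,\pi_\chi)$ of \eqref{eq:Lj} is holomorphic at $s=0$ and
$$\cL_j(0,\pi_\chi)=\mu_j(\chi)/\nu_j(\chi).$$
\end{thm}

\begin{proof}
Adding a place $v$ to $S$ multiplies $\cL_j(s,\pi_\chi)$ by a nonzero rational function of $\chi_v(\varpi_v)^jq_v^{-s}$. The image of $\varpi_v$ in $\Gamma$ has infinite order. So we may enlarge $S$.

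We use the auxiliary groups familiar from Shahidi's induction \cite{Sha}. For $1\le j\le m$, the coroots $\alpha^\vee$ with $j\mid\langle\gamma,\alpha^\vee\rangle$ form a closed subsystem of full rank. Let $G_j$ be the simply connected Chevalley group with this system of coroots. It has a maximal Levi subgroup $M_j$ with a central isogeny $M_j\to M$, and $\gamma$ pulls back to $j$ times its fundamental weight. Lemma~\ref{lem:restrict} gives a cuspidal representation $\pi_j$ of $M_j(\A)$, which we may assume to be unramified outside $S$.

The representation $\pi_j$ is of cohomological type and hyper-critical, with $s(\pi_j)=js(\pi)$. It satisfies the Panchishkin condition. Indeed, intersect $\Phi(R_v)$ with the roots of $G_j$, and replace $\sigma_v$ by a suitable summand of its pullback. If $\chi$ is admissible for $\pi$, then $\chi^j$ is admissible for $\pi_j$, and
$$
 \cC_j(s,\chi):=\cC(js,(\pi_j)_{\chi^j})=\prod_{i\ge1}\cL_{ij}(ijs,\pi_\chi).
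$$
Apply Theorem~\ref{thm:main} to $\pi_j$, followed by the injective endomorphism of $\Lambda$ induced by $g\mapsto g^j$. We obtain $\mu_j'$ and $\nu_j'\ne0$ with $\mu'_j(\chi)=\cC_j(0,\chi)\nu_j'(\chi)$.

We claim that $\mu_j'\ne0$. Take $\chi=\chi_1\psi$, with $\psi$ of finite order. The partial $L$-values in $\cC_j(0,\chi)$ are finite and nonzero by the choice of $s_\pi$. The archimedean factors are finite and nonzero by hyper-criticality. The factors at $p$ are finite and nonzero whenever all the characters occurring in them are ramified. For each $v\mid p$ the image of $\cO_{F_v}^\times$ in $\Gamma$ is infinite, so this holds outside the zero set of a nonzero measure. If $\mu_j'$ were zero, the product of that measure with $\nu_j'$ would vanish at every $\chi_1\psi$, which is impossible.

Where $\prod_i\mu_i'\nu_i'$ does not vanish, every $\cC_i(s,\chi)$ is holomorphic and nonzero at $s=0$. M\"obius inversion writes $\cL_j(js,\pi_\chi)$ as a product of integer powers of these functions. Let $\mu_j$ and $\nu_j$ be the resulting numerator and denominator, each multiplied by $\prod_i\mu'_i\nu_i'$.
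\end{proof}

\subsection{Non-vanishing in cyclotomic towers}
Below, $\psi$ runs through the characters of finite order of $\Gal(F(\mu_{p^\infty})/F)$, viewed as Hecke characters.

\begin{thm}\label{thm:nonvanishing}
Let $\pi$ be a cuspidal representation of $M(\A)$ of cohomological type with $s(\pi)\ge0$, satisfying the Panchishkin condition at $p$. Suppose that $\pi\otimes|\gamma|^k$ is hyper-critical for some integer $k\ge0$ with $s(\pi)+k>s_\pi$. Then, for all but finitely many $\psi$, the function $L^S(s,\pi^u,r_1\otimes\psi)$ is holomorphic and nonzero at $s=s(\pi)$.
\end{thm}

For example, suppose that $s(\pi)=\frac12$ and that $\pi^u$ is tempered. Then we may take $k=1$, and the criticality hypothesis is $|\langle\xi^u_\tau,\alpha^\vee\rangle|>3j/2$ for $\alpha\in\Phi_j$. By Example~\ref{ex:panch}(b), it is then enough that $\pi$ be nearly ordinary at a completely split prime $p$.

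\begin{proof}
By \eqref{eq:hyper}, the representations $\pi\otimes|\gamma|^i$, $0\le i\le k$, are all hyper-critical, with the same chambers. Write $\Gal(F(\mu_{p^\infty})/F)=\Delta\times\Gamma$, with $\Delta$ finite and $\Gamma\simeq\Z_p$. For each character $\psi_0$ of $\Delta$ and each $i$, Theorem~\ref{thm:single} applies to $\pi_{\psi_0}\otimes|\gamma|^i$. Indeed, we may take for $\chi_1$ the product of $|\cdot|^{k-i}$ with a suitable character of $\Delta$.

A nonzero measure on $\Z_p$ has finitely many zeros. For almost all $\psi$ the factors at $p$ and at infinity are finite and nonzero, as in the preceding proof. So for almost all $\psi$, each of the functions
$$
 L^S(s+i,\pi_\psi,r_1)/L^S(s+i+1,\pi_\psi,r_1),\qquad0\le i<k,
$$
is holomorphic and nonzero at $s=0$. The same holds for $L^S(s+k,\pi_\psi,r_1)$, because $s(\pi)+k>s_\pi$. The product of these $k+1$ functions is $L^S(s+s(\pi),\pi^u,r_1\otimes\psi)$.
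\end{proof}

\begin{cor}\label{cor:CM}
Suppose that $F$ contains a CM field. Let $\pi$ be any cuspidal representation of $M(\A)$ of cohomological type, and let $1\le j\le m$. For every sufficiently large prime $p$ that splits completely in $F$, there is a unitary Hecke character $\chi_0$ such that
$$L^S(s,\pi^u,r_j\otimes\chi_0\psi)$$
is holomorphic and nonzero at $s=\frac12$ for all but finitely many $\psi$. Here $S$ is any finite set containing the places above $p\infty$ and those where $\pi$ or $\chi_0$ ramifies.
\end{cor}

\begin{proof}
A single Euler factor away from $p$ is finite and nonzero for almost all $\psi$, so we may enlarge $S$. Passing to $G_j$ and $\pi_j$ as in the proof of Theorem~\ref{thm:single}, we may assume $j=1$. Take $p$ so large that $\pi$ is unramified above $p$.

Choose a CM type $\Sigma_0\subset\Sigma$ lifted from a CM subfield, and an integer $k\ge0$ with $k+\frac12>s_\pi$. For every integer $n$ there is an algebraic Hecke character $\chi$ whose type is $n$ on $\Sigma_0$ and $1-2s(\pi)-n$ on $\bar\Sigma_0$. Then $s(\pi_\chi)=\frac12$. For large $n$, the representation $\pi_\chi\otimes|\gamma|^k$ satisfies \eqref{eq:hyper}. Moreover, the weights of $\pi_\chi$ are then positive on $\Phi(N)$ for $\tau\in\Sigma_0$ and negative on $\Phi(N)$ for $\tau\in\bar\Sigma_0$.

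Each $v\mid p$ corresponds to a single $\tau$. Put $R_v=P$ if $\tau\in\Sigma_0$, and $R_v=\bar P$ otherwise. By Example~\ref{ex:panch}(a), $\pi_\chi$ satisfies the Panchishkin condition. Apply Theorem~\ref{thm:nonvanishing} to $\pi_\chi$, and take $\chi_0=\chi/|\chi|$.
\end{proof}

\end{document}
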